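\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\Zr}{{\mathcal Z}_{\rm rev}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The space of Zoll Finsler two-spheres]{Contractibility of the space of Zoll Finsler two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of all Zoll Finsler metrics on the two-sphere, reversible or not, is contractible.
More precisely, it strongly deformation retracts to the canonical round metric by a deformation which preserves reversibility, and the same holds on the projective plane.
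This extends a theorem of Sabourau on reversible projective planes.
The deformation is obtained by running the curvature flow in the space of geodesics, on the curves dual to the points of the surface.
We also show that the space of Zoll Finsler metrics on~$\RP^n$ is disconnected for infinitely many~$n$.
\end{abstract}

\maketitle

\section{Introduction}

A Finsler metric on a closed manifold is called \emph{Zoll} if its geodesics are simple closed curves sharing a common length.
Finsler metrics are not assumed to be reversible in this article.
The standard reference on the subject is~\cite{besse}.
The only closed surfaces carrying Zoll metrics are the sphere and the projective plane.
Among Riemannian metrics, the sphere has an infinite-dimensional family of them, \cf~\cite{guillemin}, while those of the projective plane have constant curvature, \cf~\cite{besse}.
Among Finsler metrics, both surfaces have infinite-dimensional families, \cf~\cite[Appendix]{sab}.

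\medskip

Whether the Zoll Riemannian metrics on the two-sphere form a connected space is a well-known open problem, \cf~\cite[Question~200]{berger}.
Sabourau~\cite{sab} raised its Finsler counterpart:

\medskip

\noindent \emph{Do the Zoll Finsler metrics of a given closed manifold form a connected space?}

\medskip

He proved that the \emph{reversible} Zoll Finsler metrics on the \emph{projective plane}, with normalized length, strongly deformation retract to the canonical metric~$g_0$.
His proof moves the geodesics by the curvature flow of~$g_0$, as in the work of Hsu~\cite{hsu} on smooth projective planes, and recovers a metric from the moving curves by the Crofton construction of \'Alvarez Paiva and Berck~\cite{AB}.
On the sphere, it covers the reversible metrics whose geodesics all bisect the $g_0$-area; any other geodesic shrinks to a point under the flow.
Moreover, Crofton formulas only produce reversible metrics.
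Both the case of general spheres and the non-reversible case are left open in~\cite{sab}, and we are not aware of later results on either.
The geodesic flow of a Zoll two-sphere is known to be conjugate to the round one, \cf~\cite{ABHS}, but such a conjugacy does not provide a path of fiberwise convex Hamiltonians.

\medskip

We settle both cases.
Denote by~$\ZZ(M)$ the space of Zoll Finsler metrics with geodesic length~$2\pi$ if $M=S^2$, and~$\pi$ if $M=\RP^n$, endowed with the $C^\infty$ topology.
Let $\Zr(M)$ be the subspace of reversible metrics.

\begin{theorem} \label{theo:main}
Let $M$ be the two-sphere or the projective plane.
There is a strong deformation retraction of~$\ZZ(M)$ to~$g_0$ which preserves~$\Zr(M)$ and commutes with the isometries of~$g_0$.
In particular, $\ZZ(M)$ and~$\Zr(M)$ are contractible.
\end{theorem}

The retraction of~$\Zr(\RP^2)$ is the case obtained in~\cite{sab}.
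We derive Theorem~\ref{theo:main} from the following statement, which involves no background metric.
A metric is called \emph{round} if it is Riemannian of constant curvature one.
The \emph{reverse} of a Finsler metric~$F$ is $\bar F(v)=F(-v)$.

\begin{theorem} \label{theo:natural}
Let $M$ be the two-sphere or the projective plane.
There is a strong deformation retraction of~$\ZZ(M)$ onto the space of round metrics which commutes with the action of~$\Diff(M)$ and with $F \mapsto \bar F$.
\end{theorem}

Thus, a Zoll Finsler surface can be made round without losing any of its isometries.
Equivariant homotopies pass to orbit spaces and restrict to fixed point sets, so we obtain the following.

\begin{corollary}
For $M=S^2$ or~$\RP^2$, the moduli spaces $\ZZ(M)/\Diff(M)$ and $\Zr(M)/\Diff(M)$ are contractible.
So are the spaces of $G$-invariant metrics in~$\ZZ(M)$ and in~$\Zr(M)$, for every group~$G$ of isometries of~$g_0$.
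\end{corollary}

The question above therefore has a positive answer for all closed surfaces.
For general manifolds, the answer is negative.

\begin{theorem} \label{theo:high}
The spaces $\ZZ(\RP^n)$ and~$\Zr(\RP^n)$ are disconnected for $n=9$ and for infinitely many other values of~$n$.
\end{theorem}

The proof of Theorem~\ref{theo:natural} goes as follows.
The oriented geodesics of a Zoll two-sphere form a sphere~$\Gamma$ with a natural area form, and those passing through a point~$x$ form a simple closed curve of~$\Gamma$, the \emph{dual curve} of~$x$.
Unlike the geodesics, the dual curves \emph{always} bisect the area, \cf~Section~\ref{sec:dual}.
We put on~$\Gamma$ a round metric with this area form, whose curvature flow takes all the dual curves to great circles, \cf~Section~\ref{sec:flow}.
The moving curves determine a convex curve in each cotangent plane, up to translation by the differential of a function.
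We single out the translation by a condition at time $t=\infty$.
The maximum principle then shows that the convex curves surround the origin at all times, so that they define Finsler metrics, \cf~Section~\ref{sec:metrics}.
This step replaces the Crofton formula and does not need reversibility.

\medskip

Several ingredients come from earlier work.
The duality between points and geodesics is classical, see~\cite{bryant}, \cite{LM}, \cite{AB}, and so is the area constraint on projections of closed Legendrian curves, see~\cite{arnold}.
Counting zeros of the linearized curvature flow to keep a family of curves nondegenerate is the method of~\cite{hsu} and~\cite{sab}.
Hsu also established the convergence of families and, for projective planes, the nondegeneracy of the limit; we prove here the versions we need.
Our lift of the curvature flow is the Legendrian flow of Smoczyk~\cite{smoczyk}, with a particular normalization.

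\medskip

Our deformation is not designed to stay among Riemannian metrics, and it does not solve the Riemannian problem.
Note also that simplicity of the geodesics is part of the definition, as in~\cite{sab}, and is used in the proof.
It is automatic for reversible Finsler two-spheres all of whose geodesics are closed, see~\cite{lange} and the references there.
We do not treat non-reversible metrics with self-intersecting geodesics.

\section{Preliminaries}

This section collects what we need about Finsler metrics, round metrics and the curvature flow.
Until Section~\ref{sec:deform}, $M$ is an oriented two-sphere.
We write~$\Sph$ for the unit sphere of~$\R^3$ and~$\lambda_0$ for its area form.

\begin{definition}
A \emph{Finsler metric} is a positively $1$-homogeneous function~$F$ on the tangent bundle, smooth and positive off the zero section, such that the fiberwise Hessian of~$F^2$ is positive definite there.

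Let $P=(T^*M \setminus 0)/\R_{>0}$.
This manifold is diffeomorphic to~$\RP^3$, and the projection $p:P \to M$ is a bundle of oriented circles~$P_x$.
A one-form~$\alpha$ on~$P$ is \emph{semibasic} if it vanishes on the vertical vectors.
Equivalently, it is the pull-back of the tautological form by a fiber-preserving map $\Phi_\alpha:P \to T^*M$.
For $v \in T_xM$, let $\tilde v$ denote any lift of~$v$ along~$P_x$, and define a function on~$P_x$ by
\[
u_v=\alpha(\tilde v)=\Phi_\alpha(\cdot)(v).
\]
The bracket of a vertical field and a projectable field is vertical.
Hence, for every vertical vector~$W$,
\begin{equation} \label{eq:du}
du_v(W)=d\alpha(W,\tilde v).
\end{equation}

Identifying~$P$ with the unit cotangent bundle of a Finsler metric~$F$ gives a semibasic contact form~$\alpha_F$, whose Reeb flow is the cogeodesic flow of~$F$.
\end{definition}

The following criterion is close to the description of Finsler metrics by enveloping functions, \cf~\cite{BI}.

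\begin{lemma} \label{lem:convex}
Let $\alpha$ be a semibasic form.
The map~$\Phi_\alpha$ is a diffeomorphism onto the unit cotangent bundle of a Finsler metric if and only if, for every $v \neq 0$,
\begin{enumerate}
\item $u_v$ has exactly two critical points, both nondegenerate; \label{i:crit}
\item $u_v$ takes both signs. \label{i:sign}
\end{enumerate}
The metric is then $F(v)=\max u_v$, and it depends continuously on~$\alpha$.
\end{lemma}

\begin{proof}
Consider the plane curve $c=\Phi_\alpha|_{P_x}$.
All the functions~$u_v$ with $v\neq 0$ have nondegenerate critical points exactly when $c'$ and~$c''$ are everywhere independent.
In this case, the direction of~$c'$ turns monotonically, and if it makes $m$ full turns, each~$u_v$ has $2m$ critical points.
Thus, \eqref{i:crit} holds for all $v \neq 0$ if and only if $c$ is an embedded convex curve with nonvanishing curvature.
Condition~\eqref{i:sign} then says that the origin lies inside~$c$.
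These are precisely the dual unit circles of Finsler norms, the norm being the support function of~$c$.
Since the maximum of~$u_v$ is unique and nondegenerate, smoothness of~$F$ and continuity in~$\alpha$ follow from the implicit function theorem.
\end{proof}

\begin{lemma} \label{lem:round}
On a two-sphere, one can associate a round metric~$R(k)$ with every Riemannian metric~$k$, so that $R(k)=k$ if $k$ is round.
Given also a smooth positive density~$\mu$ of mass~$4\pi$, one can associate with~$(k,\mu)$ a round metric~$R(k,\mu)$ of area density~$\mu$.
Both maps are continuous and commute with all diffeomorphisms.
\end{lemma}

\begin{proof}
There is a $k$-conformal diffeomorphism~$\varphi$ onto~$\Sph$ depending continuously on~$k$, \cf~\cite{EE}.
The conformal barycenter of the measure~$\varphi_*dA_k$ exists, is unique and varies continuously, \cf~\cite{DE}.
Composing with a M\"obius map, we can therefore arrange that $\int \varphi \, dA_k=0$, and this determines~$\varphi$ up to~$O(3)$.
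Set $R(k)=\varphi^*g_0$.
If $k$ is round, an isometry onto~$\Sph$ satisfies the normalization, so $R(k)=k$.

For the second map, we use Moser's argument.
Let $g=R(k)$, write $\mu=f \, dA_g$ and solve ${\rm div}_g \nabla w=1-f$.
The isotopy~$(\psi_\tau)$ generated by $\nabla w/(1-\tau+\tau f)$ satisfies $\psi_1^*\mu=dA_g$.
Set $R(k,\mu)=(\psi_1)_*g$.
\end{proof}

\begin{definition}
Let $q$ be an immersed closed curve in~$\Sph$, with arclength~$s$.
Put $T=q_s$, $N=q \times T$ and $\kappa=\langle T_s,N \rangle$.
The \emph{curvature flow} is the evolution $\partial_t q=\kappa N$.
Along this flow, \cf~\cite{gage},
\begin{gather}
\partial_t \, ds=-\kappa^2 ds, \qquad \partial_t\partial_s=\partial_s\partial_t+\kappa^2\partial_s, \qquad \partial_t\kappa=\kappa_{ss}+\kappa+\kappa^3, \label{eq:evol} \\
\partial_t q=\kappa N, \qquad \partial_t T=\kappa_s N, \qquad \partial_t N=-\kappa q-\kappa_s T. \label{eq:frame}
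\end{gather}
An embedded curve is \emph{bisecting} if it bounds two discs of area~$2\pi$.
By the Gauss--Bonnet formula, this means that $\oint \kappa \, ds=0$.
\end{definition}

\begin{theorem}[\cite{ang90}, \cite{gage}, \cite{grayson}] \label{theo:csf}
The curvature flow of a bisecting curve has the following properties.
\begin{enumerate}
\item It exists for all $t \geq 0$ and consists of bisecting curves.
Their curvature tends uniformly to zero and their length decreases to~$2\pi$. \label{i:GG}
\item It depends smoothly on the initial curve.
In particular, on bounded time intervals, it takes smooth families of curves to smooth families, continuously for the $C^\infty$ topology. \label{i:dep}
\item If $|\kappa| \leq K$ during~$[t-1,t]$, then $|\partial_s^m\kappa| \leq C(m,K)$ at time~$t$. \label{i:shi}
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{ang88}] \label{theo:sturm}
Let $y \not\equiv 0$ be a smooth solution on $S^1 \times [0,t_1]$ of $\partial_t y=a y_{\sigma\sigma}+b y_\sigma+cy$, with smooth coefficients and $a>0$.
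For $t>0$, the number of zeros of~$y(\cdot,t)$ is finite and nonincreasing.
It drops strictly across any time in~$(0,t_1)$ at which $y(\cdot,t)$ has a multiple zero.
\end{theorem}

\section{Dual curves of Zoll Finsler two-spheres} \label{sec:dual}

In this section, we turn a Zoll Finsler metric into a family of bisecting curves of~$\Sph$ parametrized by~$M$.

\begin{definition}
A \emph{bisecting family} is a smooth map $q:P \to \Sph$ whose restriction to each fiber~$P_x$ is a bisecting embedding.
We regard $T$, $N$ and~$\kappa$ as functions on~$P$, and $\partial_s$ as a vertical vector field.
Define one-forms on~$P$ by
\[
\omega_1=\langle dq,T \rangle, \qquad \omega_2=\langle dq,N \rangle, \qquad \omega_3=\langle dT,N \rangle.
\]
Their values on~$\partial_s$ are $1$, $0$ and~$\kappa$.
For $v \in T_xM$, the function $y_v=\omega_2(\tilde v)$ on~$P_x$ is the normal variation of the curve~$q|_{P_x}$ in the direction~$v$.
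The family is \emph{admissible} if, for every $v \neq 0$, the function~$y_v$ has exactly two zeros, both simple.
\end{definition}

The structure equations of the frame~$(q,T,N)$ give
\begin{equation} \label{eq:struct}
d\omega_2=\omega_1 \wedge \omega_3, \qquad -d\omega_3=\omega_1 \wedge \omega_2=q^*\lambda_0.
\end{equation}
Applying~\eqref{eq:du} to the semibasic form~$\omega_2$, we get
\begin{equation} \label{eq:ys}
\partial_s y_v=\omega_3(\tilde v)-\kappa \, \omega_1(\tilde v).
\end{equation}
Similarly, for every semibasic form~$\alpha$ with $d\alpha=q^*\lambda_0$,
\begin{equation} \label{eq:us}
\partial_s u_v=y_v.
\end{equation}

Denote by~$\hat\varphi$ the lift to~$P$ of a diffeomorphism~$\varphi$ of~$M$, and by~$\iota$ the involution $\xi \mapsto -\xi$ of~$P$.

\begin{proposition} \label{prop:dual}
With every $F \in \ZZ(M)$ one can associate an admissible family~$q_F$, defined up to a rotation of~$\Sph$, such that
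\begin{enumerate}
\item the fibers of~$q_F$ are the cogeodesic orbits of~$F$, and $d\alpha_F=q_F^*\lambda_0$; \label{i:fib}
\item $q_{\varphi^*F}=q_F \circ \hat\varphi$ and $q_{\bar F}=-q_F \circ \iota$, up to rotations; \label{i:nat}
\item near any given metric, $q_F$ can be chosen continuously in~$F$. \label{i:cont}
\end{enumerate}
\end{proposition}

\begin{proof}
The Reeb field~$X$ of $\alpha=\alpha_F$ generates a free action of~$\R/2\pi\Z$.
Let $q:P \to \Gamma$ be the quotient map.
It is a principal bundle with connection~$\alpha$, and $d\alpha=q^*\lambda$ for an area form~$\lambda$, which orients~$\Gamma$.
Since $\pi_1(P)$ has order two, $\Gamma$ is a sphere and the Euler number is~$\pm 2$.
Hence $\int_\Gamma \lambda=4\pi$.

We first construct a metric on~$\Gamma$.
Let $V$ be a nonvanishing vertical field.
Along~$P_x$, the vector~$dp(X)$ describes the unit circle of~$F$ regularly, and its derivative along~$V$ is~$dp([V,X])$.
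Thus $(X,V,[V,X])$ is a frame, whose last two vectors span~$\ker\alpha$.
Multiplying~$V$ by a function~$f$ multiplies $d\alpha(V,[V,X])$ by~$f^2$.
The condition $|d\alpha(V,[V,X])|=1$ therefore determines~$V$ up to sign.
For $\eta \in T^*_\gamma\Gamma$, set
\[
|\eta|_k^2=\int_{q^{-1}(\gamma)} \eta(dq(V))^2 \, |\alpha|.
\]
If this vanishes, then $q^*\eta$ kills~$V$ along the orbit.
It then kills~$[V,X]$ as well, so $\eta=0$.
We have thus defined a Riemannian metric~$k$ on~$\Gamma$.
Identify $(\Gamma,R(k,|\lambda|))$ with~$\Sph$ by an orientation-preserving isometry, and let $q_F:P \to \Sph$ be the resulting map.
Property~\eqref{i:fib} holds by construction.
Property~\eqref{i:nat} follows from Lemma~\ref{lem:round} and the relations $\alpha_{\varphi^*F}=\hat\varphi^*\alpha_F$ and $\alpha_{\bar F}=-\iota^*\alpha_F$.

The curve~$q|_{P_x}$ is immersed because $X$ is not vertical.
It is injective because the geodesics are simple.
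Let $D$ be a disc bounded by its image.
As $\alpha$ vanishes on~$P_x$, this circle is a closed horizontal lift of~$\partial D$.
The holonomy around~$\partial D$ is therefore trivial, that is, $\int_D \lambda \in 2\pi\Z$.
Since $0<\int_D\lambda<4\pi$, the curve is bisecting.
Admissibility follows from~\eqref{eq:us} and Lemma~\ref{lem:convex}.

For~\eqref{i:cont}, fix $F_* \in \ZZ(M)$.
For $F$ close to~$F_*$, average $q_{F_*}:P \to \R^3$ over the circle action of~$F$ and project the result radially to~$\Sph$.
This map depends continuously on~$F$ and equals~$q_{F_*}$ for $F=F_*$.
It is thus a submersion, constant on the orbits of~$F$.
It induces a covering $\Gamma \to \Sph$, which must be a diffeomorphism.
Under this identification, $q$, $\lambda$ and~$k$ depend continuously on~$F$.
So does~$R(k,|\lambda|)$, and so does its isometry onto~$\Sph$ once we prescribe the images of a point and of a direction at this point.
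\end{proof}

\section{Curvature flow of bisecting families} \label{sec:flow}

Given a bisecting family~$q$, let $q^t$ be the bisecting family obtained by applying the curvature flow to every curve~$q|_{P_x}$ for a time~$t$.
In this section, we show that $q^t$ converges together with its derivatives in the directions of~$M$.
Results of this kind are due to Hsu~\cite[\S3]{hsu}, whose Poincar\'e inequality is used in the first step below.
We give a proof because we need uniformity with respect to~$q$.

\begin{proposition} \label{prop:conv}
The families~$q^t$ converge to a bisecting family~$q^\infty$ of great circles.
For every~$k$,
\[
\|q^t-q^\infty\|_{C^k(P)}+\|\kappa^t\|_{C^k(P)}=O(e^{-t}),
\]
uniformly for $q$ in any compact set of bisecting families.
The map $(q,t) \mapsto q^t$ is continuous for $t \in [0,\infty]$.
\end{proposition}

\begin{proof}
Fix a compact set of families.
All the estimates below are uniform over this set and over~$M$.
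Denote by~$L$ the length of a curve and by $\|\cdot\|$ the norm of~$L^2(ds)$ on it.

\medskip

\noindent \emph{Step 1: decay of the curvature.}
On a bisecting curve, $L \geq 2\pi$ and $\oint \kappa \, ds=0$.
Also, $\oint \kappa T \, ds=0$ since $N_s=-\kappa T$.
Suppose that
\begin{equation} \label{eq:small}
L<3\pi \quad \text{and} \quad \|\kappa\|<\varepsilon_0
\end{equation}
for a small universal constant~$\varepsilon_0$.
By the Frenet equations, the frame of the curve stays $O(\varepsilon_0)$-close to that of a great circle.
Hence $L$ is close to~$2\pi$, and $T$ is uniformly close to $e_1\cos s+e_2\sin s$ for an orthonormal pair~$(e_1,e_2)$.
The Fourier coefficient of order~$0$ of~$\kappa$ thus vanishes, and those of order~$\pm 1$ are $O(\varepsilon_0)\|\kappa\|$.
This gives $\|\kappa_s\|^2 \geq 3\|\kappa\|^2$.
As $\kappa$ has a zero, $K=\max|\kappa|$ satisfies $K^2 \leq 2\|\kappa\| \|\kappa_s\| \leq 2\|\kappa_s\|^2$.
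By~\eqref{eq:evol},
\[
\frac{d}{dt}\|\kappa\|^2=-2\|\kappa_s\|^2+2\|\kappa\|^2+\oint\kappa^4 ds \leq -\|\kappa_s\|^2 \leq -3\|\kappa\|^2.
\]
The open condition~\eqref{eq:small} is therefore preserved by the flow.
By Theorem~\ref{theo:csf} and compactness, all our curves satisfy it after a common time.
It follows that $\|\kappa\|^2$, $L-2\pi$ and $\int_t^\infty K^2$ are~$O(e^{-3t})$.
The maximum principle gives $K' \leq (1+K^2)K$ almost everywhere, so
\[
K(t)^2 \leq C\int_{t-1}^t K^2=O(e^{-3t}).
\]
By Theorem~\ref{theo:csf}.\eqref{i:shi} and interpolation, $\partial_s^m\kappa=O(e^{-t})$ for every~$m$.

Cover~$M$ by finitely many closed coordinate discs, and use coordinates~$(x,\sigma)$ on~$P$ over each of them, with $\sigma \in \R/2\pi\Z$.
Write $ds=e^r d\sigma$, so that $\partial_t r=-\kappa^2$.
By induction on~$m$, the functions $\partial_\sigma^m r$ are bounded and $\partial_\sigma^m\kappa=O(e^{-t})$.

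\medskip

\noindent \emph{Step 2: slow growth of the $x$-derivatives.}
Call a function \emph{tame} if it and each of its $\sigma$-derivatives (equivalently, $s$-derivatives) are $O(e^{\varepsilon t})$ for every $\varepsilon>0$.
Tame functions form an algebra containing $\kappa$, $r$ and~$e^{\pm r}$.
We show by induction on the length of the multi-index~$\beta$ that $\phi=\partial_x^\beta\kappa$ and $\psi=\partial_x^\beta r$ are tame.

Note that $\kappa_{ss}=e^{-2r}(\kappa_{\sigma\sigma}-r_\sigma\kappa_\sigma)$.
Apply~$\partial_x^\beta$ to the evolution equations of $\kappa$ and~$r$, and to the identity $\oint \kappa e^r d\sigma=0$.
By the induction hypothesis, the following hold up to tame terms:
\begin{gather*}
\partial_t\phi=\phi_{ss}+(1+3\kappa^2)\phi-2\kappa_{ss}\psi-\kappa_s\psi_s, \\
\partial_t\psi=-2\kappa\phi, \qquad \oint\phi \, ds=-\oint\kappa\psi \, ds.
\end{gather*}
Fix~$m$ and set
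\[
A=\sum_{j=0}^m\|\partial_s^j\phi\|^2, \qquad D=\sum_{j=0}^m\|\partial_s^{j+1}\phi\|^2, \qquad E=A+\sum_{j=0}^m\|\partial_s^j\psi\|^2.
\]
We differentiate~$E$ using~\eqref{eq:evol}, and integrate by parts the terms coming from~$\phi_{ss}$ and the single term containing~$\partial_s^{m+1}\psi$.
Since $\kappa$ and its $s$-derivatives tend to zero, we obtain
\[
E' \leq -2D+2A+o(1)(D+E)+b\sqrt{E}
\]
as $t \to \infty$, where $b=b(t)$ is $O(e^{\varepsilon t})$ for every $\varepsilon>0$.
After enlarging~$b$, Wirtinger's inequality gives
\[
A \leq \Big(\frac{L}{2\pi}\Big)^2 D+\frac1L\Big(\oint\phi \, ds\Big)^2 \leq (1+o(1))D+o(1)E+b^2.
\]
As $A \leq E$, it follows that $E' \leq o(1)E+b\sqrt E+3b^2$ for large~$t$.
Hence, for every $\varepsilon>0$, we eventually have $E' \leq \varepsilon E+C_\varepsilon b^2$, and so $E=O(e^{2\varepsilon t})$.
Since $m$ is arbitrary, $\phi$ and~$\psi$ are tame by the Sobolev inequality.

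\medskip

\noindent \emph{Step 3: convergence.}
We now know that $\|\kappa\|_{C^0(P)}=O(e^{-3t/2})$ and that $\|\kappa\|_{C^l(P)}=O(e^{\varepsilon t})$ for all $l$ and~$\varepsilon$.
By interpolation, $\kappa=O(e^{-t})$ in every~$C^k(P)$.
Thus $r$ converges in every~$C^k$, and $\kappa_s=O(e^{-t})$ in every~$C^k$.
Gronwall's lemma, applied to the linear system~\eqref{eq:frame} and to its derivatives, bounds~$(q,T,N)$ in every~$C^k$.
Therefore $\partial_t q=O(e^{-t})$ in every~$C^k$, which proves the estimate.
The limit curves are immersed, of curvature zero and of length~$2\pi$, so they are embedded great circles.

By Theorem~\ref{theo:csf}.\eqref{i:dep} and uniform convergence, $(q,t) \mapsto q^t$ is continuous on the product of our compact set with~$[0,\infty]$.
This suffices, since the space of bisecting families is metrizable.
\end{proof}

\section{Zoll Finsler metrics along the curvature flow} \label{sec:metrics}

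In this section, we show that an admissible family remains admissible up to $t=\infty$ and defines a Zoll Finsler metric at each time.
We begin by choosing a semibasic primitive of~$(q^t)^*\lambda_0$.

\begin{lemma} \label{lem:theta}
Let $q$ be a bisecting family.
There is a unique bounded smooth function~$\theta$ on $P \times [0,\infty)$ such that
\begin{equation} \label{eq:theta}
\theta_s=\kappa, \qquad \partial_t\theta=\kappa_s+\theta.
\end{equation}
With $\theta^\infty=0$, the function $\theta^t \in C^\infty(P)$ depends continuously on~$q$ and $t \in [0,\infty]$.
\end{lemma}

\begin{proof}
Since $\oint\kappa \, ds=0$, there is a unique function~$\vartheta$ with $\vartheta_s=\kappa$ and $\oint\vartheta \, ds=0$ on every fiber.
By~\eqref{eq:evol}, the function $f=\partial_t\vartheta-\kappa_s-\vartheta$ satisfies $f_s=0$.
Differentiating $\oint\vartheta \, ds=0$ in time gives $f=L^{-1}\oint\kappa^2\vartheta \, ds$.
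By Proposition~\ref{prop:conv}, both $\vartheta$ and~$f$ are $O(e^{-t})$ in every~$C^k$, uniformly on compact sets of families.
The function
\[
\theta^t=\vartheta^t+\int_t^\infty e^{t-\tau}f^\tau \, d\tau
\]
has the required properties.
Two solutions of~\eqref{eq:theta} differ by $e^t$ times a function on~$M$, which proves uniqueness.
\end{proof}

For $t \in [0,\infty]$, define a one-form on~$P$ by
\[
\alpha^t=d\theta^t-\omega_3^t.
\]
It is semibasic by~\eqref{eq:theta}, and $d\alpha^t=(q^t)^*\lambda_0$ by~\eqref{eq:struct}.
Let $u_v^t=\alpha^t(\tilde v)$ and $y_v^t=\omega_2^t(\tilde v)$.

\begin{lemma} \label{lem:heat}
For every $v \in T_xM$, the functions $u=u_v^t$ and $y=y_v^t$ on~$P_x$ satisfy $y=u_s$ and
\[
\partial_t u=u_{ss}+u, \qquad \partial_t y=y_{ss}+(1+\kappa^2)y.
\]
\end{lemma}

\begin{proof}
The relation $y=u_s$ is~\eqref{eq:us}.
Choose~$\tilde v$ independent of~$t$, and denote the derivative along~$\tilde v$ by a dot.
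Then $u=\dot\theta-\langle \dot T,N \rangle$.
By \eqref{eq:frame} and~\eqref{eq:theta}, the derivative of~$\kappa_s$ along~$\tilde v$ appears in~$\partial_t u$ twice with opposite signs, and there remains
\[
\partial_t u=\dot\theta+\kappa\langle \dot T,q \rangle=u+\omega_3(\tilde v)-\kappa \, \omega_1(\tilde v).
\]
By~\eqref{eq:ys}, this equals $u+y_s$.
Differentiating in~$s$ and using~\eqref{eq:evol} yields the equation for~$y$.
\end{proof}

To reach $t=\infty$, we use the fact that a function with zero mean and only two zeros is controlled by its first Fourier coefficient.

\begin{lemma} \label{lem:cheb}
There is a constant~$C$ with the following property.
If $f$ is a continuous real function on~$\R/2\pi\Z$ with zero mean and exactly two zeros, then
\[
\Big|\int \phi f \, d\sigma\Big| \leq C \, \|\phi\|_{C^2} \Big|\int e^{i\sigma}f \, d\sigma\Big|
\]
for every $C^2$ function~$\phi$.
In particular, $\int e^{i\sigma}f \, d\sigma \neq 0$.
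\end{lemma}

\begin{proof}
We may assume that $\phi$ is real, that the zeros of~$f$ are~$\pm\delta$ with $0<\delta \leq \frac\pi2$, and that $f$ has the sign of $\chi=\cos\sigma-\cos\delta$.
Let $\ell=a+b\sin\sigma$ agree with~$\phi$ at~$\pm\delta$.
Then $|a| \leq \max|\phi|$ and $|b| \leq \frac\pi2\max|\phi'|$.
On~$[-\pi,\pi]$, the Lagrange remainder formula gives
\[
|\phi-\ell| \leq \tfrac12 \max|\phi''-\ell''| \, |\sigma^2-\delta^2|.
\]
On the same interval, $|\sigma \pm \delta| \leq \frac{3\pi}{2}$, so
\[
|\chi|=2\,\big|\sin\tfrac{\sigma-\delta}{2}\sin\tfrac{\sigma+\delta}{2}\big| \geq c \, |\sigma^2-\delta^2|
\]
for a universal $c>0$.
Hence $|(\phi-\ell)f| \leq C'\|\phi\|_{C^2} \, \chi f$.
We conclude by noting that $\int\chi f=\int f\cos\sigma$ and $\int\ell f=b\int f\sin\sigma$.
\end{proof}

The normal~$N$ of~$q^\infty$ is constant along each fiber~$P_x$.
It defines a smooth map $\nu:M \to \Sph$.
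Differentiating $\langle q,\nu \rangle=\langle T,\nu \rangle=0$, we find
\begin{equation} \label{eq:limit}
y_v^\infty=-\langle q^\infty,d\nu(v) \rangle, \qquad u_v^\infty=\langle T^\infty,d\nu(v) \rangle.
\end{equation}
Here, $q^\infty$ and~$T^\infty$ both describe the unit circle of the plane~$\nu(x)^\perp$, and this plane contains~$d\nu(v)$.

\begin{proposition} \label{prop:adm}
If $q$ is admissible, then $q^t$ is admissible for every $t \in [0,\infty]$, and $\nu$ is a diffeomorphism.
\end{proposition}

\begin{proof}
Fix a nonzero vector $v \in T_xM$ and let $y=y_v^t$.
For small~$t$, this function has exactly two zeros.
Since $y=u_s$, it has at least two zeros at all times.
By Lemma~\ref{lem:heat} and Theorem~\ref{theo:sturm}, it has exactly two zeros, both simple, for every finite~$t$.

Parametrize~$P_x$ by the arclength~$\sigma$ of the limit curve, and put $\phi=e^{i\sigma}$.
Let $a(t)=\oint\phi \, y \, ds$, where $s$ is the arclength at time~$t$.
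By~\eqref{eq:evol} and Lemma~\ref{lem:heat},
\[
a'(t)=\oint\phi \, (y_{ss}+y) \, ds=\oint(\phi_{ss}+\phi) \, y \, ds.
\]
Since $\phi_{\sigma\sigma}+\phi=0$, Proposition~\ref{prop:conv} shows that $\phi_{ss}+\phi$ is $O(e^{-t})$ in~$C^2$.
Applying Lemma~\ref{lem:cheb} to $f=y \, ds/d\sigma$, we obtain $a(0) \neq 0$ and
\[
|a'(t)| \leq Ce^{-t}|a(t)|.
\]
Therefore $|a(\infty)| \geq e^{-C}|a(0)|>0$, and $y_v^\infty \not\equiv 0$.
By~\eqref{eq:limit}, this means that $d\nu(v) \neq 0$ and that $y_v^\infty$ has exactly two zeros, both simple.
Finally, $\nu$ is a local diffeomorphism between two-spheres, hence a diffeomorphism.
\end{proof}

We can now construct the metrics.

\begin{theorem} \label{theo:metrics}
Let $q$ be an admissible family.
For every $t \in [0,\infty]$, the formula $F^t(v)=\max u_v^t$ defines a metric $F^t \in \ZZ(M)$, which depends continuously on~$(q,t)$.
Its geodesics are the curves
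\[
\{ x \in M \mid \gamma \in q^t(P_x) \}, \qquad \gamma \in \Sph.
\]
Furthermore, $F^\infty$ is the round metric~$\nu^*g_0$.
\end{theorem}

\begin{proof}
Let $v \neq 0$.
By Proposition~\ref{prop:adm} and~\eqref{eq:us}, the function~$u_v^t$ has exactly two critical points, both nondegenerate.
By~\eqref{eq:limit}, the function~$u_v^\infty$ takes both signs.
If we had $u_v^t \geq 0$ at some finite time, then the maximum principle for $\partial_t u=u_{ss}+u$ would give $u_v^\tau \geq 0$ for all $\tau \geq t$, and so $u_v^\infty \geq 0$.
This is absurd, and $u_v^t \leq 0$ is excluded in the same way.
By Lemma~\ref{lem:convex}, $F^t$ is a Finsler metric depending continuously on~$(q,t)$, and $(P,\alpha^t)$ is identified with its unit cotangent bundle.

We claim that the frame map $(q^t,T,N):P \to SO(3)$ is a diffeomorphism.
Let $W$ lie in the kernel of its differential, so that $\omega_i(W)=0$ for $i=1,2,3$, and let $v=dp(W)$.
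By~\eqref{eq:ys}, the function~$y_v^t$ has a multiple zero at the basepoint of~$W$.
Hence $v=0$, and then $\omega_1(W)=0$ forces $W=0$.
The frame map is thus a covering.
Both fundamental groups have order two, and the claim follows.

Consequently, $q^t$ is a circle fibration, and $T$ makes exactly one turn along each of its fibers.
These fibers are tangent to the kernel of $d\alpha^t=(q^t)^*\lambda_0$, so they are the cogeodesic orbits of~$F^t$.
Their length is
\[
\Big|\oint\alpha^t\Big|=\Big|\oint\omega_3^t\Big|=2\pi.
\]
They project injectively to~$M$, because $q^t$ is injective on every~$P_x$.
Hence $F^t \in \ZZ(M)$.
Finally, \eqref{eq:limit} gives $F^\infty(v)=|d\nu(v)|$.
\end{proof}

\section{Deforming Zoll Finsler surfaces} \label{sec:deform}

We now assemble the retractions, first on the sphere and then on the projective plane.

\begin{proof}[Proof of Theorems \ref{theo:main} and~\ref{theo:natural} for the two-sphere]
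Let $F \in \ZZ(S^2)$, and let $(F^t)$ be the path of metrics given by Theorem~\ref{theo:metrics} for $q=q_F$.
Rotating~$q_F$ does not change this path.
It therefore depends only on~$F$, and does so continuously by Proposition~\ref{prop:dual}.\eqref{i:cont}.

The metric~$F^0$ may differ from~$F$.
However, $\alpha_F-\alpha^0$ is closed and semibasic, so it equals~$p^*df$ for some function~$f$ on~$M$.
Hence $F=F^0+df$.
For $\tau \in [0,1]$, consider the form $\alpha_F-\tau \, p^*df$.
Its functions~$u_v$ differ from those of~$\alpha_F$ by constants, and their maxima $(1-\tau)F(v)+\tau F^0(v)$ are positive for all $v \neq 0$.
As $u_{-v}=-u_v$, they take both signs.
By Lemma~\ref{lem:convex}, $F-\tau \, df$ is a Finsler metric.
It has the same unparametrized geodesics as~$F$, with the same lengths.
Thus
\[
H_\tau(F)=
\begin{cases}
(1-\tau)F+\tau F^0 & \text{if } 0 \leq \tau \leq 1, \\
F^{(\tau-1)/(2-\tau)} & \text{if } 1 \leq \tau \leq 2
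\end{cases}
\]
defines a continuous homotopy in~$\ZZ(S^2)$, from the identity to a map with values in the round metrics.

Reversing the orientation of the fibers~$P_x$ changes the signs of $\partial_s$, $T$, $N$ and~$\kappa$, and leaves $\omega_3$ and~$\theta$ unchanged.
The forms~$\alpha^t$ thus do not depend on the orientation of~$M$.
By uniqueness of the flow and of~$\theta$, replacing~$q$ by~$q \circ \hat\varphi$ replaces~$\alpha^t$ by~$\hat\varphi^*\alpha^t$, and so~$F^t$ by~$\varphi^*F^t$.
Replacing~$q$ by~$-q$ changes the signs of $\omega_3$, $\kappa$ and~$\theta$.
Hence, replacing~$q$ by $-q \circ \iota$ replaces~$\alpha^t$ by~$-\iota^*\alpha^t$, and so~$F^t$ by its reverse.
By Proposition~\ref{prop:dual}.\eqref{i:nat}, the maps~$H_\tau$ commute with diffeomorphisms and with reversal.

If $F$ is round, its isometry group is transitive on unit vectors and preserves~$H_\tau(F)$.
So $H_\tau(F)$ is a constant multiple of~$F$, and the constant is one because of the length of the geodesics.
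This proves Theorem~\ref{theo:natural}.

To obtain Theorem~\ref{theo:main}, we follow~$H$ by the homotopy
\begin{equation} \label{eq:last}
g \mapsto R((1-\tau)g+\tau g_0), \qquad 0 \leq \tau \leq 1,
\end{equation}
on round metrics, viewed as quadratic forms.
By Lemma~\ref{lem:round}, it joins~$g$ to~$g_0$, fixes~$g_0$ and commutes with the isometries of~$g_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:main} and~\ref{theo:natural} for the projective plane]
Let $F$ be the lift to~$S^2$ of a metric in~$\ZZ(\RP^2)$, and let $A$ be the antipodal map.
The geodesics of the projective plane are all freely homotopic.
Suppose that they are contractible.
Then $2F \in \ZZ(S^2)$, and by Proposition~\ref{prop:dual}.\eqref{i:nat}, the map~$A$ acts on its sphere of oriented geodesics as a rotation.
So $A$ preserves an oriented geodesic of~$F$.
Its projection has length~$\frac\pi2$, a contradiction.

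The geodesics therefore lift to $A$-invariant simple closed curves of length~$2\pi$.
That is, $F \in \ZZ(S^2)$ and $q_F \circ \hat A=q_F$.
By uniqueness of the curvature flow, $q_F^t \circ \hat A=q_F^t$ for all $t \in [0,\infty]$.
Hence every geodesic of~$H_\tau(F)$ is $A$-invariant, and so is the metric~$H_\tau(F)$ by equivariance.
It follows that $H_\tau(F)$ descends to an element of~$\ZZ(\RP^2)$.
Since the diffeomorphisms of~$\RP^2$ lift to~$S^2$, this proves Theorem~\ref{theo:natural}.
The homotopy~\eqref{eq:last} also preserves $A$-invariance, which gives Theorem~\ref{theo:main}.
\end{proof}

\section{Appendix}

This appendix contains the proof of Theorem~\ref{theo:high}.
Pulling back a metric by exotic diffeomorphisms to find several components of a space of metrics is an idea of Hitchin~\cite{hitchin}.
The relation between refocusing geodesics and twisted spheres is classical, \cf~\cite[Appendix~C]{besse}.

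\medskip

Let $\Theta_{n+1}$ be the group of homotopy $(n+1)$-spheres, with $n \geq 5$.
Gluing two discs defines a homomorphism $\Sigma:\pi_0\Diff^+(S^n) \to \Theta_{n+1}$, which is onto by~\cite{smale}.
By smooth approximation, $\Sigma$ extends to a locally constant function on the orientation-preserving $C^1$ diffeomorphisms.

\begin{proposition} \label{prop:high}
Let $n \geq 5$ be odd.
The round metrics of~$\RP^n$ meet at least $|2\Theta_{n+1}|$ connected components of~$\ZZ(\RP^n)$.
\end{proposition}

\begin{proof}
We lift all the metrics to $S^n \subset \R^{n+1}$ and fix $x \in S^n$.
Given~$F$ and a $g_0$-unit vector $w \in T_xS^n$, let $\gamma_w$ be the $F$-geodesic with initial velocity~$w/F(w)$.
All these geodesics meet at time~$\pi$.
The index form of~$\gamma_w|_{[0,\pi]}$ with fixed endpoints therefore has nullity~$n-1$ for every~$(F,w)$.
Hence its index, which counts the conjugate points in~$(0,\pi)$, is locally constant in~$(F,w)$.
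The metrics whose geodesics are noncontractible in~$\RP^n$ and for which this index is zero thus form an open and closed subset~$\ZZ_0$ of~$\ZZ(\RP^n)$.
It contains the round metrics.

For $F \in \ZZ_0$, we have $\gamma_w(t+\pi)=-\gamma_w(t)$.
Define $E_F:S^n \to S^n$ by
\[
E_F(x\cos r+w\sin r)=\gamma_w(\ell), \qquad \ell=\arg(\cos r+iF(w)\sin r) \in [0,\pi],
\]
for $r \in [0,\pi]$.
The derivative~$\partial_r\ell$ is positive, and it equals~$F(w)$ at $r=0$ and $r=\pi$.
As there are no conjugate points in~$(0,\pi)$, the map~$E_F$ is a local diffeomorphism away from~$\pm x$.
At $r=0$ and $r=\pi$, it has the same value and the same $r$-derivative as the identity.
Hence
\[
E_F-{\rm id}=\sin^2 r \; G_F(r,w),
\]
where $G_F$ is smooth on $[0,\pi] \times S^{n-1}$ and depends continuously on~$F$.
It follows that $E_F$ is of class~$C^1$, is tangent to the identity at~$\pm x$, and depends continuously on~$F$ in the $C^1$ topology.
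Being a local diffeomorphism of~$S^n$, it is a diffeomorphism, and it preserves the orientation.
Thus $F \mapsto \Sigma(E_F)$ is a locally constant function on~$\ZZ_0$.

Let $a \in \Theta_{n+1}$.
Write $a=\Sigma(\varphi)$, where, after an isotopy, $\varphi$ is supported in a small disc avoiding~$\pm x$.
The diffeomorphism $\psi=\varphi \circ A\varphi A$ commutes with the antipodal map~$A$.
Since $n$ is odd, $A$ is isotopic to the identity, so $\Sigma(\psi)=2a$.
The metric $F=\psi_*g_0$ descends to a round metric on~$\RP^n$, and $E_F=\psi$.
Every element of~$2\Theta_{n+1}$ is therefore attained by a round metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:high}]
Round metrics are reversible.
By Proposition~\ref{prop:high}, it is enough to find odd integers~$n$ for which $\Theta_{n+1}$ has odd torsion.
For $n=9$, we have $\Theta_{10} \simeq \Z/6\Z$, \cf~\cite{KM}.
More generally, let $l$ be an odd prime and $m=2l(l-1)-2$.
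The $m$-th stable stem contains an element of order~$l$, \cf~\cite{toda}.
Since $m$ is even, the image of the $J$-homomorphism has no odd torsion.
The natural homomorphism $\Theta_m \to {\rm coker} \, J$ has an image of index at most two, \cf~\cite{KM}.
Hence $\Theta_m$ has $l$-torsion, and we can take $n=m-1$.
\end{proof}

The metrics distinguished above are all isometric.
We do not know whether the moduli space $\ZZ(\RP^n)/\Diff(\RP^n)$ is connected for $n \geq 3$.

\end{document}
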